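\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remo}{Remark}
\numberwithin{equation}{section}

\newcommand{\Br}{\mathbb{R}}
\newcommand{\Bz}{\mathbb{Z}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[Magnetic flows without conjugate points]
{Critical value and topological entropy of magnetic flows without conjugate points on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37J51, Secondary 37B40, 53C22}
\keywords{magnetic flows, conjugate points, topological entropy, horocycle flow}

\begin{abstract}
We study magnetic flows, and more generally convex Hamiltonian systems, on closed
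surfaces. We show that on an energy level without conjugate points every orbit is a
leaf of a foliation of the universal covering by orbits. It follows that every level
which projects onto the surface and lies below Ma\~n\'e's critical value of the universal
covering has conjugate points. This was known for almost every such level. Using the
leaves as barriers, we then prove that for a magnetic field which does not change sign
the only flows without conjugate points and with zero topological entropy are the geodesic
flows of flat tori and the horocycle flows of constant curvature. The same holds for
fields of varying sign, apart from one doubly critical case.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected, oriented Riemannian surface with Gaussian curvature
$K$ and universal covering $\tM$, and let $J$ be the rotation by $\pi/2$. All data are
smooth. Given $f:M\to\Br$, a unit speed curve with
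$\nabla_{\dot\gamma}\dot\gamma=fJ\dot\gamma$ is called an \emph{$f$-geodesic}. We write
$\gamma_v$ for the one with initial vector $v$, on $M$ as well as on $\tM$. The
\emph{magnetic flow} $\phi^t(v)=\dot\gamma_v(t)$ on the unit tangent bundle $\pi:SM\to M$
describes a charge of energy $1/2$ in the field $f\,dA$. The other energies correspond to
the multiples of $f$. If $f$ is constant and $K\equiv-f^2<0$, then $\phi^t$ is a
\emph{horocycle flow}.

The horocycle flow has no conjugate points, its energy is exactly Ma\~n\'e's critical
value, and its topological entropy vanishes. We ask whether it is extremal in two senses.
Can a level below the critical value be free of conjugate points? And is there, in higher
genus, any other magnetic flow with neither conjugate points nor entropy?

Let $X$ be the geodesic vector field on $SM$, $V$ the generator of the rotations of the
fibres, and $Y=[V,X]$. The magnetic flow is generated by $X+fV$. In the first theorem $f$
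may be replaced by any function $\lambda$ on $SM$.

\begin{dfn}[conjugate points]
The flow $\phi^t$ of $F=X+\lambda V$ has no conjugate points if $d\phi^t(V)$ is never
contained in the span of $F$ and $V$ for $t\neq0$.
\end{dfn}

\noindent{\bf Theorem~I.}
{\it Suppose that the flow of $X+\lambda V$ has no conjugate points. Then for every
$v\in S\tM$ there is a unit vector field $T$ on $\tM$ with $T(\pi v)=v$ whose graph is
invariant under the lifted flow. It is Lipschitz, with a constant independent of $v$.}
\medskip

Now let $H:T^*M\to\Br$ be a Tonelli Hamiltonian, i.e.\ fibrewise superlinear with positive
definite fibre Hessian. We allow the symplectic form to be twisted by a $2$-form on $M$.
Put $e_0=\max_x\min_pH(x,p)$. \emph{Ma\~n\'e's critical value} $c\le\infty$ of the
universal covering is the infimum of $\sup H$ over the Lagrangian graphs in $T^*\tM$,
see \cite{CIPP,BP}. In the magnetic case $e_0=0$ and
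$$
c=\inf\Big\{\sup\tfrac12|\theta|^2 \;\Big|\; \theta \text{ is a primitive of } f\,dA
\text{ on }\tM\Big\}.
$$

\noindent{\bf Theorem~II.}
{\it For a Tonelli Hamiltonian on a closed surface, every level $\{H=e\}$ with
$e_0<e<c$ has conjugate points.}
\medskip

For the result on entropy we split the critical value into two parts.

\begin{dfn}[one-sided critical values]
For $M$ of genus at least two, $c^+$ and $c^-$ denote the least non-negative numbers such that
$$
-c^-\Per(\Omega)\le\int_\Omega f\,dA\le c^+\Per(\Omega)
$$
for all bounded sets $\Omega\subset\tM$ of finite perimeter. We call $(g,f)$ doubly
critical if $c^+=c^-=1$.
\end{dfn}

A field which does not change sign is never doubly critical, since one of $c^\pm$ is zero.
\medskip

\noindent{\bf Theorem~III.}
{\it Suppose that the magnetic flow of $(g,f)$ has no conjugate points. If the genus is at
least two, suppose also that $(g,f)$ is not doubly critical. Then the topological entropy
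vanishes if and only if the flow is the geodesic flow of a flat torus or a horocycle flow.
In all other cases the number of free homotopy classes containing a closed $f$-geodesic
of length at most $t$ grows exponentially in $t$.}
\medskip

In the last theorem nothing is assumed about conjugate points.
\medskip

\noindent{\bf Theorem~IV.}
{\it Every uniquely ergodic magnetic flow on a closed oriented surface is a horocycle
flow. So is every minimal one which is not doubly critical.}

\begin{remo}~
\begin{enumerate}
\item[1)]
Anosov levels lie above the critical value, by G.~Contreras, R.~Iturriaga, G.~P.~Paternain
and M.~Paternain \cite{CIPP}; see \cite{BP} for the twisted case. The question whether
levels without conjugate points satisfy $e\ge c$ arose from this work. Contreras \cite{Co}
proved, in all dimensions, that almost every level below $c$ has conjugate points.
Theorem~II answers the question for surfaces.
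\item[2)]
As far as we know, the problem of characterizing horocycle flows among magnetic flows is
due to G.~P.~Paternain; compare \cite{Pa} and the problem list \cite{BM}. He showed that
zero asymptotic Maslov index and zero Liouville action characterize them, and he proved
the first part of Theorem~IV under the assumption $c=1/2$. The torus case of Theorem~III is
E.~Hopf's argument \cite{Ho}; compare \cite{Bi}. In higher genus, positive entropy is well
known for $c<1/2$, see \cite{BP}, and the recent study \cite{GR} of flows without conjugate
points works under that hypothesis. G.~B.~Guglielmo and A.~J.~Garc\'ia \cite{GG} obtain the
dichotomy of Theorem~III, even for the Liouville entropy, under the stronger assumption of
no focal points.
\item[3)]
The idea behind Theorem~III is taken from E.~Glasmachers and G.~Knieper \cite{GK}, who build
on J.~Denvir and R.~S.~MacKay \cite{DM}. For geodesic flows on $T^2$ they use recurrence to
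repeat a crossing of non-closed geodesics, assemble the pieces into convex barriers, and
shorten one curve behind the barriers for each binary word. Here the flow is irreversible,
and we have a barrier on one side only. We shorten by minimizing over regions, as
I.~A.~Taimanov does in \cite{Ta}.
\item[4)]
Our argument does not decide the doubly critical case of Theorem~III, nor the analogue of
Theorem~II in higher dimensions.
\end{enumerate}
\end{remo}

Section two collects the tools. In section three we construct the foliations and prove
Theorems~I and~II. Section four contains the barrier argument. In section five we show that
the required barriers exist as soon as a set of orbits of positive measure escapes with
linear speed. The last section identifies the flows for which this does not happen.

\section{Topological Entropy, Jacobi Fields and Minimizing Regions}

We use Bowen's definition of the topological entropy by separated sets, through the
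following standard criterion.

\begin{lemma}\label{entropy}
If the number $N(t)$ of free homotopy classes containing a closed $f$-geodesic of length
at most $t$ grows exponentially, then the topological entropy is positive.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be small compared with the injectivity radius, and choose one closed
$f$-geodesic in each class. At least $N(t)/(1+t/\varepsilon)$ of them have their lengths
in a common interval of size $\varepsilon$. Two of these which stayed $\varepsilon$-close
during $[0,t]$ would be homotopic. So their initial vectors are
$(t,\varepsilon)$-separated.
\end{proof}

Let $F=X+\lambda V$. If $aF+yY+zV$ is a vector field along an orbit which is invariant under
$d\phi^t$, then $\dot a=\lambda y$, $z=\dot y$ and
\begin{equation}\label{jacobi}
\ddot y-V(\lambda)\,\dot y+\mathbb K\,y=0,\qquad \mathbb K=K-Y(\lambda)+\lambda^2 .
\end{equation}
Its projection to $M$ is $a\dot\gamma+yJ\dot\gamma$. There are no conjugate points exactly
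if non-trivial solutions of \eqref{jacobi} vanish at most once. For magnetic flows
$V(\lambda)=0$ and $\mathbb K(v)=K-df(Jv)+f^2$.

\begin{dfn}
For $v\in SM$ let $I(v)$ be the set of all $r\in\Br$ such that the solution of
\eqref{jacobi} along the orbit of $v$ with $y(0)=1$, $\dot y(0)=r$ is positive on $\Br$.
\end{dfn}

\begin{lemma}\label{green}
If there are no conjugate points, then each $I(v)$ is a non-empty interval, and
$\{(v,r)\mid r\in I(v)\}$ is compact.
\end{lemma}

\begin{proof}
Convexity follows from linearity. Write $y=y_1+ry_2$, where $y_2(0)=0$ and $\dot y_2(0)=1$.
We have $y_2(-1)<0<y_2(1)$ uniformly in $v$. Hence positivity of $y$ on $[-1,1]$ gives a
uniform bound for $|r|$. A non-trivial non-negative solution is positive, so the set in
question is closed. Finally, the solution with $y(0)=1$ and $y(n)=0$ is positive on
$(-\infty,n)$. A subsequence of these solutions converges to a positive one as
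$n\to\infty$.
\end{proof}

The endpoints of $I(v)$ are the slopes of the Green bundles, which need not be continuous.
We will integrate them by means of the following form of Peano's theorem.

\begin{theorem}[see \cite{AC}, Chapter 2]\label{peano}
On a closed manifold, consider a compact subset of the tangent bundle with non-empty convex
fibres. Then through every point there is a Lipschitz curve, defined on $\Br$, whose
velocity lies in this subset almost everywhere.
\end{theorem}

The role of the curve shortening flow in \cite{GK} will be played by the regularity theorem
for minimizing regions.

\begin{theorem}[see \cite{Ma,Mo}]\label{regular}
Let $E$ be a set of locally finite perimeter in an oriented Riemannian surface. Suppose
that, in an open set $W$, it minimizes $\Per(E)-\int_Ef\,dA$ under all changes supported
in small balls. Then, after changing $E$ by a null set, $\partial E\cap W$ is a smooth
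one-dimensional submanifold, closed in $W$. Oriented with $E$ on their left, its components
are $f$-geodesics.
\end{theorem}

\section{Foliations by Orbits and the Critical Value}

In this section the flow of $F=X+\lambda V$ has no conjugate points. We look for invariant
surfaces tangent to a plane field which is not uniquely integrable, a problem familiar from
the work of D.~Burago and S.~Ivanov \cite{BI}. They will be swept out by solutions of
\begin{equation}\label{inclusion}
\dot v(s)\in Y(v(s))+I(v(s))\,V(v(s))\qquad\text{for almost all }s .
\end{equation}

\begin{dfn}
A patch is a simply connected surface $\Omega$ without boundary, together with an
orientation preserving local isometry to $M$ and a locally Lipschitz unit vector field $T$.
We require that $T$ is complete and that the velocity of each of its integral curves is
mapped to an orbit of $F$.
\end{dfn}

We denote the flow of $T$ by $\tau^t$, and do not distinguish between vectors on $\Omega$
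and their images in $SM$.

\begin{lemma}\label{strip}
Let $v:(a,b)\to SM$ be a Lipschitz solution of \eqref{inclusion}. Then the map
$u(s,t)=\pi\phi^t(v(s))$ makes $(a,b)\times\Br$ a patch with $T=\partial_t$.
\end{lemma}

\begin{proof}
The map $u$ is locally Lipschitz, and $\partial_tu=\phi^t(v(s))$ is continuous. Almost
everywhere $\partial_su=x\,\partial_tu+y\,J\partial_tu$, where $y$ is a positive solution of
\eqref{jacobi} with $y(0)=1$. By Lemma~\ref{green}, for bounded $t$ we have $|x|\le C$ and
$C^{-1}\le y\le C$.

Take normal coordinates at $u(s_0,t_0)$ with first axis along $\partial_tu$. Near
$(s_0,t_0)$ the derivative of $u$ then lies in an arbitrarily small neighborhood of the
compact convex set of matrices
$\left(\begin{smallmatrix}1&x\\0&y\end{smallmatrix}\right)$ with these bounds. All of them
are invertible. Integrating along segments we see that $u$ is locally bi-Lipschitz, hence a
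local homeomorphism. We pull back the smooth structure, the orientation and the metric.
Then $T=\phi^t(v(s))$ is locally Lipschitz.
\end{proof}

\begin{lemma}\label{slope}
Let $(\Omega,T)$ be a patch and $\sigma$ an integral curve of $JT$. Then $v=T\circ\sigma$
solves \eqref{inclusion}. Moreover $|\nabla T|\le C$ almost everywhere, with $C$
independent of the patch.
\end{lemma}

\begin{proof}
At a point $s$ of differentiability we have $\dot v(s)=Y+rV$ for some $r$. The solution
$y$ of \eqref{jacobi} with $y(0)=1$, $\dot y(0)=r$ is the normal component of
$\partial_s\tau^t(\sigma(s))$. The map $\tau^t$ is locally bi-Lipschitz and preserves the
integral curves of $T$. So for $s'$ near $s$ the distance from $\tau^t(\sigma(s'))$ to the
local integral curve through $\tau^t(\sigma(s))$ is at least a constant times $|s'-s|$.
Hence $y(t)\ne0$ for all $t$, i.e.\ $r\in I(v(s))$. The last claim follows from
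$\nabla_TT=\lambda JT$, $\nabla_{JT}T=rJT$ and Lemma~\ref{green}.
\end{proof}

\begin{proof}[Proof of Theorem~I]
Consider patches with a base point at which $T$ is the image of $v$. One exists by
Theorem~\ref{peano} and Lemma~\ref{strip}. Order them by open embeddings which respect the
base point, the map to $M$ and $T$. Such embeddings are unique, and the union of a chain is
a patch. So there is a maximal patch $\Omega$.

We claim that $JT$ is complete on $\Omega$. Otherwise there is a maximal integral curve
$\sigma:(a,b)\to\Omega$ with, say, $b<\infty$. By Lemma~\ref{slope} and
Theorem~\ref{peano}, $T\circ\sigma$ extends to a solution of \eqref{inclusion} on
$(a,b+1)$. Let $\Sigma=(a,b+1)\times\Br$ be the patch given by Lemma~\ref{strip}, and let
$\Sigma_-=(a,b)\times\Br$.

Since $T$ has no zeros, $\Omega$ is a plane. By the Poincar\'e--Bendixson theory, $T$ and
$JT$ have no closed orbits, and each orbit of $T$ meets $\sigma$ at most once. Therefore
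$(s,t)\mapsto\tau^t(\sigma(s))$ embeds $\Sigma_-$ into $\Omega$, and we can glue $\Sigma$
to $\Omega$ along $\Sigma_-$.

The result is a Hausdorff space. Indeed, suppose that $(s_n,t_n)\in\Sigma_-$ converges to
$(b,t)$ and that $\tau^{t_n}(\sigma(s_n))$ converges in $\Omega$. As $T$ is complete,
$\sigma(s_n)$ converges too, which contradicts the maximality of $\sigma$. By van Kampen's
theorem the glued surface is simply connected. It is thus a strictly larger patch, and the
claim follows.

Now let $\sigma$ be the integral curve of $JT$ starting at any point $q\in\Omega$. For a
uniform $\varepsilon>0$, the projection to $M$ of $(s,t)\mapsto\tau^t(\sigma(s))$,
$|s|,|t|\le\varepsilon$, has in normal coordinates a derivative within $1/10$ of a fixed
isometry. So it is injective and covers a ball of radius $\varepsilon/2$. Hence the closed
ball of radius $\varepsilon/2$ about $q$ is compact. It follows that $\Omega$ is complete,
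so that it is the universal covering of $M$. The Lipschitz bound is contained in
Lemma~\ref{slope}.
\end{proof}

\begin{proof}[Proof of Theorem~II]
Passing to a double cover we may assume $M$ oriented. For $e>e_0$ the level meets each
fibre in a closed curve of positive curvature. So $p\mapsto\partial_pH/|\partial_pH|$ is a
fibre preserving diffeomorphism from the level to $SM$. It carries each orbit to the unit
tangent lift of its projection. Hence it carries the Hamiltonian vector field to a positive
multiple of a field $X+\lambda V$.

Suppose that the level has no conjugate points. Its Green bundles are tangent to the level,
contain the flow direction and are transverse to the vertical \cite{CI}. They provide a
nowhere vanishing solution of \eqref{jacobi} along each orbit. By Sturm's separation
theorem, Theorem~I applies.

We obtain a Lipschitz graph in the lifted level which is invariant under the flow. Almost
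every tangent plane of this graph contains the Hamiltonian vector field and lies in
$\ker dH$, so it is Lagrangian. The graph therefore differs from a smooth Lagrangian graph
by the differential of a $C^1$ function. Approximating this function by smooth ones in the
fine $C^1$ topology gives $c\le e$.
\end{proof}

From now on $\lambda=f$. If $T$ is as in Theorem~I, then $\nabla_TT=fJT$ and $|T|=1$ imply
\begin{equation}\label{calib}
d\,T^\flat=f\,dA,\qquad\text{equivalently}\qquad \operatorname{div}(-JT)=f ,
\end{equation}
where $T^\flat=g(T,\cdot)$.

\begin{cor}\label{leaves}
Suppose that the magnetic flow has no conjugate points and that $M$ has genus at least two.
\begin{enumerate}
\item[(a)] We have $c^+\le1$ and $c^-\le1$.
\item[(b)] Every $f$-geodesic in $\tM$ is a properly embedded line.
\item[(c)] If $v\ne w$ are unit vectors at the same point of $\tM$ and $st>0$, then
$\gamma_v(s)\neq\gamma_w(t)$.
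\item[(d)] Let $Q$ be the closed left side of an $f$-geodesic in $\tM$, let $B$ be a ball,
and let $E\subset B$ have finite perimeter in $B$, with $E\setminus Q$ relatively compact
in $B$. Then
$$
\Per(E\cap Q,B)\le\Per(E,B)-\int_{E\setminus Q}f\,dA .
$$
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from \eqref{calib} and the divergence theorem. Part (b) holds for the
orbits of any complete Lipschitz vector field without zeros on a plane.

For (c) let $T_v,T_w$ be fields as in Theorem~I, and write $T_v^\flat-T_w^\flat=dh$. Then $h$
is non-decreasing along $\gamma_v$ and non-increasing along $\gamma_w$. Both are strict near
time $0$.

For (d) apply the divergence theorem to $-JT$ on $E\setminus Q$. On $\partial Q$ this field
is the outer unit normal of $Q$. Hence $\int_{E\setminus Q}f\,dA$ is at most the perimeter
of $E$ outside $Q$ minus the length of the trace of $E\setminus Q$ on $\partial Q$. Passing
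from $E$ to $E\cap Q$ removes the former and adds at most the latter.
\end{proof}

\section{Barriers Made of Crossing Orbits}

In this section and the next, $M$ has genus at least two and the magnetic flow has no
conjugate points. We fix an auxiliary hyperbolic metric $g_0$, compactify $\tM$ to a closed
disc, and denote the group of covering transformations by $\Gamma$. A \emph{line} is a
complete oriented $g_0$-geodesic in $\tM$. It is called \emph{realized} if some
$f$-geodesic converges to its two endpoints, in the same order.

We recall a standard fact of hyperbolic geometry. For each $\varepsilon>0$ there is
$L(\varepsilon)$ such that every broken $g_0$-geodesic in $\tM$ with segments of length at
least $L(\varepsilon)$ and interior angles at least $\varepsilon$ is an embedded
quasi-geodesic, with constants depending only on $\varepsilon$.

\begin{dfn}
A broken $g_0$-geodesic is called left-turning if, for some $\varepsilon>0$, its segments
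have length at least $L(\varepsilon)$ and it turns to the left at every vertex by an angle
in $[\varepsilon,\pi-\varepsilon]$.
\end{dfn}

The region on the left of a bi-infinite left-turning path in $\tM$ is locally convex, hence
convex. So it is the intersection of the left half-planes of the segments.

\begin{lemma}[Fundamental Lemma]\label{fund}
Assume $c^-<1$. Let $\mathcal S$ be a finite set of $g_0$-geodesic segments in $M$ whose
lifts lie on realized lines. Then there is $C$ such that every closed left-turning path
made of $n$ segments from $\mathcal S$ is freely homotopic to a closed $f$-geodesic of
length at most $Cn$.
\end{lemma}

\begin{proof}
The letters $C$ and $D$ denote constants independent of the path.

\emph{The barrier.}
For each segment in $\mathcal S$ fix a lift and an $f$-geodesic realizing its line, and
transport these choices by $\Gamma$. Lift the closed path to a path $\sigma$ with segments
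$\sigma_i$, $i\in\Bz$, and let $w\in\Gamma$ satisfy $w\sigma_i=\sigma_{i+n}$. Let $\ell_i$ be
the line of $\sigma_i$ and $\gamma_i$ the chosen $f$-geodesic. We denote the closed left
sides of $\ell_i$ and $\gamma_i$ by $P_i$ and $Q_i$, and put
$$
P=\bigcap_iP_i,\qquad Q=\bigcap_iQ_i .
$$
Both sets are invariant under $w$, and $\partial P=\sigma$.

Let $A_i$ be the open arc at infinity on the right of $\ell_i$. Since $\sigma$ turns to the
left, the forward endpoint of $\ell_i$ lies in $A_{i+1}$ and the backward endpoint lies in
$A_{i-1}$. Thus
$$
\overline{A_i}\subset A_{i-1}\cup A_i\cup A_{i+1}.
$$
The sets $P_i$ and $Q_i$ do not accumulate on $A_i$, while their complements accumulate
only on $\overline{A_i}$. Consequently
$$
(P_{i-1}\cap P_i\cap P_{i+1})\setminus Q_i\qquad\text{and}\qquad
(Q_{i-1}\cap Q_i\cap Q_{i+1})\setminus P_i
$$
are bounded. Up to $\Gamma$ there are only finitely many triples of consecutive segments,
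so these sets lie within a uniform distance $D$ of $\sigma_i$. We conclude that $P$ and $Q$
agree outside the $D$-neighborhood of $\sigma$.

The fixed points of $w$ lie in the closure of $P$, so they are not endpoints of any
$\ell_i$. Therefore each $\gamma_i$ projects to a proper curve in the cylinder
$Z=\tM/\langle w\rangle$, and each compact subset of $\tM$ meets only finitely many
$\gamma_i$.

\emph{Shortening.}
We now regard $\sigma$, $P$ and $Q$ as subsets of $Z$. Cover the $D$-neighborhood of
$\sigma$ by at most $Cn$ balls of radius $D+1$ centered on $\sigma$, and remove them from
$P$. This gives a set $E_1\subset Q$ with
$$
\Per(E_1)\le Cn,\qquad \operatorname{area}(Q\setminus E_1)\le Cn .
$$
Let $\rho$ be the signed $g_0$-distance from the closed $g_0$-geodesic of $Z$, positive on
the left. For large $R$ we have $\{\rho>R\}\subset E_1$, and $Q\cap\{\rho\le R\}$ is compact.
Hence there is a set $E$ minimizing
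$$
\mathcal F(E)=\Per(E)-\int_{E\cap\{\rho<R\}}f\,dA
\qquad\text{subject to}\qquad \{\rho>R\}\subset E\subset Q .
$$

The inequality which defines $c^-$ holds for bounded subsets of $Z$ as well. To see this,
apply it to $m$ consecutive fundamental domains of the lifted set, divide by $m$, and let
$m\to\infty$. So $\mathcal F(E)\le\mathcal F(E_1)$ yields
\begin{align*}
\Per(E)&\le\Per(E_1)+\int_{E\setminus E_1}f\,dA-\int_{E_1\setminus E}f\,dA\\
&\le Cn+c^-\big(\Per(E)+\Per(E_1)\big).
\end{align*}
As $c^-<1$, we obtain $\Per(E)\le Cn$ with a constant independent of $R$.

Next we show that the constraint $E\subset Q$ is inactive. Let $E'$ differ from $E$ only in
a compact subset of a small ball $B\subset\{\rho<R\}$. If $B$ misses $Q$, then $E\cap B$ is
empty, and $\mathcal F(E)\le\mathcal F(E')$ by the isoperimetric inequality. Otherwise lift
$B$ to $\tM$, where it is contained in all but finitely many $Q_i$. By
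Corollary~\ref{leaves}(d), intersecting $E'$ with these $Q_i$, one after the other, does not
increase $\mathcal F$. The result is an admissible set. So again
$\mathcal F(E)\le\mathcal F(E')$. By Theorem~\ref{regular}, $\partial E\cap\{\rho<R\}$ is a
smooth curve consisting of $f$-geodesics.

\emph{The closed orbit.}
Since this curve has length at most $Cn$, for large $R$ it misses a circle $\{\rho=R'\}$
with $R/2<R'<R$. If this circle lay outside $E$, then every normal ray from it to
$\{\rho>R\}$ would pass from the complement of $E$ into $E$. This would force $\Per(E)$ to
be at least a positive constant times $\cosh(R/2)$, which is impossible for large $R$. So the
circle lies in $E$.

Then $\partial E\cap\{\rho<R'\}$ is a finite union of disjoint simple closed $f$-geodesics,
and it is homologous to $\sigma$. One of them is freely homotopic to $\sigma$, and its
length is at most $Cn$.
\end{proof}

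\section{Asymptotic Directions and Their Crossings}

Let $\mu$ be the Liouville probability measure, which is invariant under $\phi^t$. Distances
in this section refer to $g_0$ on $\tM$. By Kingman's subadditive ergodic theorem the
\emph{speed}
$$
s(v)=\lim_{t\to\pm\infty}\frac{d(\gamma_v(0),\gamma_v(t))}{|t|}
$$
exists almost everywhere and in $L^1$, and it is the same for both signs. Throughout this
section we assume that $G=\{s>0\}$ has positive measure.

The first two lemmas are versions of the known construction of tracking geodesics, see
\cite{Ka}, and \cite{GGL} for surface homeomorphisms. In the latter setting, too, crossings
are known to force entropy, by different methods \cite{GM,GGL}.

\begin{lemma}
For almost every $v\in G$, a lift of $\gamma_v$ converges to points $v^\pm$ at infinity as
$t\to\pm\infty$, and $v^+\ne v^-$.
\end{lemma}

\begin{proof}
In polar coordinates $(r,\vartheta)$ about $\gamma_v(0)$ we have $r(t)=s|t|+o(t)$ and
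$|\dot\vartheta|\le C/\sinh r$. So $\vartheta$ converges at both ends, with error at most
$e^{-s|t|+o(t)}$. If the two limits agree, then $d(\gamma_v(-t),\gamma_v(t))=o(t)$. But by
the invariance of $\mu$, this distance divided by $2t$ tends to $s$ in $L^1$.
\end{proof}

Let $\psi^t$ be the geodesic flow of $g_0$ on its unit tangent bundle $S_0M$. Let
$\delta(v)$ be the distance from $\gamma_v(0)$ to the line $(v^-,v^+)$, and let
$p(v)\in S_0M$ be the direction of this line at the nearest point. The signed displacement
$a(v,t)$ of the nearest point satisfies
$$
p(\phi^tv)=\psi^{a(v,t)}p(v),\qquad a(v,t)=\int_0^ta'(\phi^uv)\,du,
$$
with a bounded function $a'$. By Birkhoff's theorem, for almost every $v\in G$ there is $D$
such that
\begin{equation}\label{density}
\{t\mid\delta(\phi^tv)\le D\}\text{ has positive density in both time directions.}
\end{equation}
Evaluating along these times we find $a(v,t)/t\to s(v)$. Define a measure $\nu$ on $S_0M$ by
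$\int\varphi\,d\nu=\int_G(\varphi\circ p)\,a'\,d\mu$.

\begin{lemma}\label{current}
The measure $\nu$ is positive, non-zero, invariant under $\psi^t$ and concentrated on
realized lines. For almost every $v\in G$ the vector $p(v)$ lies in its support. The
homology class $[\nu]\in H_1(M,\Br)$ is zero.
\end{lemma}

\begin{proof}
By the invariance of $\mu$, for every $t>0$ and every bounded Borel function $\varphi$,
$$
\int\varphi\,d\nu=\int_G\frac1t\int_0^{a(v,t)}\varphi(\psi^up(v))\,du\;d\mu(v).
$$
Letting $t\to\infty$ shows that $\nu$ is positive and invariant, and that
$\nu(N)=\int_{p^{-1}N}s\,d\mu$ for invariant sets $N$. This gives all claims but the last.

Let $\omega$ be a closed $1$-form on $M$, and let $\bar\omega$ be its time average under
$\phi^t$. Its integrals along $\gamma_v|_{[0,t]}$ and along the corresponding piece of the
line differ by at most $C(\delta(v)+\delta(\phi^tv))$. So \eqref{density} gives
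$\int\omega\,d\nu=\int_G\bar\omega\,d\mu$. Outside $G$ we have $\bar\omega=0$ almost
everywhere, because $\omega$ has a Lipschitz primitive on $\tM$. Hence
$\int\omega\,d\nu=\int_{SM}\omega(v)\,d\mu(v)$, which vanishes since $\omega(-v)=-\omega(v)$.
\end{proof}

The next lemma is where the absence of conjugate points enters this section.

\begin{lemma}\label{cross}
The support of $\nu$ contains two lines which cross.
\end{lemma}

\begin{proof}
Remove from $G$ the null sets on which the preceding statements fail, and lift $G$ to
$S\tM$. Choose $x\in\tM$ such that $G_x=G\cap S_x\tM$ has positive measure.

We first show that for each point $\xi$ at infinity the set $\{v\in G_x\mid v^+=\xi\}$ is
null. Suppose it is not. By \eqref{density} and Fatou's lemma there are $D$ and $\kappa>0$
such that, for large $t$, the set
$$
W_t=\{(u,v)\mid 1\le u\le t,\ v^+=\xi,\ \delta(v)\le D,\ \delta(\phi^uv)\le D,\
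a(v,u)\ge0\}
$$
has measure at least $\kappa t$. The map $(u,v)\mapsto\gamma_v(u)$ sends $W_t$ into the
$2D$-neighborhood of an initial piece, of length at most $Ct$, of the ray from $x$ to $\xi$.
This neighborhood has area $O(t)$.

By Corollary~\ref{leaves}(b),(c) the map is injective. Its Jacobian is the solution $y$ of
\eqref{jacobi} with $y(0)=0$, $\dot y(0)=1$. So $\int_{W_t}y=O(t)$. If $z$ is a positive
solution with $z(0)=1$, then $(z/y)^{\boldsymbol\cdot}=-y^{-2}$. Hence
$\int_1^\infty y^{-2}\le z(1)/y(1)$, which is bounded independently of $v$. H\"older's
inequality now gives the contradiction
$$
\kappa t\le\Big(\int_{W_t}y\Big)^{2/3}\Big(\int_{W_t}y^{-2}\Big)^{1/3}=O(t^{2/3}).
$$
The same argument applies to the backward endpoints.

By Egorov's theorem there is a compact set $\Theta\subset G_x$ of positive measure on which
$\gamma_v(t)\to v^\pm$ uniformly. Then $(v,t)\mapsto\gamma_v(t)$ is a continuous map from
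$\Theta\times[-\infty,\infty]$ to the closed disc, injective for each fixed $v$. Let $v$ be a
density point of $\Theta$. By the first part there are $w_k\to v$ in $\Theta$ such that the
four points $v^\pm,w_k^\pm$ are distinct.

For large $k$ the curves $\gamma_v$ and $\gamma_{w_k}$ meet only at $x$. Otherwise
$\gamma_v(s_k)=\gamma_{w_k}(t_k)$ along a subsequence, where $s_k$ and $t_k$ have opposite
signs by Corollary~\ref{leaves}(b),(c). Any limit of $(s_k,t_k)$ has equal entries, so
$(s_k,t_k)\to(0,0)$. But a short forward piece and a short backward piece with nearly the
same initial vector have only their initial point in common.

Thus the two curves cross exactly once, transversally. So their pairs of endpoints are
linked, and their lines cross.
\end{proof}

Because the flow is irreversible, we may turn only to the left at a crossing. It is not
obvious that such turns can ever lead back to where we started. They do because $[\nu]=0$.

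For finite invariant measures $\nu_1,\nu_2$ on $S_0M$, let $i(\nu_1,\nu_2)$ be the total mass,
for the product of the transverse measures, of the crossings in $M$ at which the second
geodesic points to the left of the first. Then
\begin{equation}\label{pairing}
i(\nu_1,\nu_2)-i(\nu_2,\nu_1)=[\nu_1]\cdot[\nu_2].
\end{equation}
This is clear for weighted closed geodesics, which are dense. Both terms on the left are
lower semicontinuous, and their sum is the geometric intersection number, which is
continuous \cite{Bo}. So both are continuous, and \eqref{pairing} follows.

\begin{lemma}\label{words}
There are a finite set $\mathcal S$ as in the Fundamental Lemma and constants $m,C$ such
that, for every $n$, the closed left-turning paths made of $mn$ segments from $\mathcal S$
represent at least $2^n/(Cn)$ free homotopy classes.
\end{lemma}

\begin{proof}
Fix a countable basis of the topology of $S_0M$. By Lemma~\ref{current} and Poincar\'e's
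recurrence theorem there is an invariant set of full $\nu$-measure consisting of realized
geodesics which return at arbitrarily large times to every basis set that they meet. We call
these geodesics \emph{typical}.

A \emph{gate} is a pair $(U,U')$ of basis sets with the following property for some
$\varepsilon>0$: for all $u\in U$ and $u'\in U'$, the geodesics of $u$ and $u'$ cross at times
in $[-1,1]$, and passing there from the first to the second is a left turn by an angle in
$[\varepsilon,\pi-\varepsilon]$. Every left turn at a crossing lies in a gate. We draw an
arrow from the gate $(U,U')$ to the gate $(W,W')$ if a typical geodesic meets both $U'$
and $W$.

By Lemma~\ref{cross} there is a gate $(U_0,U_0')$ with $\nu(U_0)>0$ and $\nu(U_0')>0$.
Consider this gate and all gates which can be reached from it along arrows. Let
$\mathcal R$ be the union of the typical geodesics which meet the second set of one of them.
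Let $\nu_1$ be the restriction of $\nu$ to $\mathcal R$, and $\nu_2=\nu-\nu_1$.

A left turn from a geodesic in $\mathcal R$ onto a typical geodesic leads again into
$\mathcal R$. Hence $i(\nu_1,\nu_2)=0$. Since $[\nu_2]=-[\nu_1]$, the right side of
\eqref{pairing} vanishes, and so $i(\nu_2,\nu_1)=0$. As $\nu_1(U_0')=\nu(U_0')>0$, this
forces $\nu_2(U_0)=0$. Therefore some geodesic in $\mathcal R$ meets $U_0$, and we have found
a cycle of arrows through gates $(U_j,U_j')$, $j\in\Bz/m\Bz$. Running through it twice if
necessary, we may assume $m\ge2$. Let $\varepsilon$ be valid for all its gates, and put
$L=L(\varepsilon)$.

For each $j$ choose a piece of a typical geodesic of length at least $L+2$ from $U_j'$ to
$U_{j+1}$. For $j=0$ choose also a second piece, with the same initial vector and at least
$L+2$ longer. Joining the pieces at the gates we obtain two loops, based at the same vertex,
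which can be concatenated in any order to left-turning paths. Let $\mathcal S$ be the set of
their segments.

The $2^n$ words of length $n$ in the two loops give distinct elements of $\Gamma$. Indeed,
lift two different words from the same base point. At their first difference one path turns
left, while the other goes straight on for a distance at least $L$. The two remaining parts
together form a broken geodesic with segments of length at least $L$ and interior angles at
least $\varepsilon$. So its endpoints are distinct.

Each of these elements has translation length $O(n)$. Its axis passes within a bounded
distance of the base point, since the periodic lift is a uniform quasi-geodesic. A closed
geodesic of length $O(n)$ has only $O(n)$ lifts meeting a fixed ball. So each conjugacy class
contains at most $Cn$ of our elements.
\end{proof}

\section{Characterization of Horocycle Flows}

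It remains to treat the case in which almost every orbit has zero speed. We write $A$ for
the area of $M$ and $\chi$ for its Euler characteristic. The quantity computed in the next
lemma is Paternain's Liouville action, and its combination with Hopf's identity below
follows \cite{Pa}.

\begin{lemma}\label{action}
Suppose that $\chi<0$, that there are no conjugate points, and that $s=0$ almost everywhere.
Then $\big(\int_Mf\,dA\big)^2=-2\pi\chi A$.
\end{lemma}

\begin{proof}
Put $b=\frac1{2\pi\chi}\int_Mf\,dA$ and write $f\,dA=bK\,dA+d\beta$. Let $\alpha$ and $\eta$
be the $1$-forms on $SM$ which are dual to $X$ and $V$ in the frame $X,Y,V$. The form
$\Lambda=\alpha-\pi^*\beta+b\eta$ satisfies
$$
\Lambda(F)(v)=1-\beta(v)+bf .
$$

Given $v\in S\tM$, let $T$ be as in Theorem~I. We have $T^*\alpha=T^\flat$ and
$T^*\eta=d\vartheta+\eta_0$, where $\vartheta$ is the angle of $T$ in a smooth frame on
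$\tM$, and $\eta_0$ is smooth with $d\eta_0=-K\,dA$. By \eqref{calib} the continuous form
$T^\flat-\beta+b\eta_0$ is closed, so it equals $dh_0$ for a $C^1$ function $h_0$. Then
$h=h_0+b\vartheta$ satisfies $dh=T^*\Lambda$. This form is bounded, so $h$ is Lipschitz on
$\tM$. Along $\gamma_v$ the derivative of $h$ is $\Lambda(F)$. Therefore
$$
\Big|\int_0^t\Lambda(F)(\phi^uv)\,du\Big|\le C\,d(\gamma_v(0),\gamma_v(t)).
$$
By Birkhoff's theorem, $0=\int\Lambda(F)\,d\mu=1+\frac bA\int_Mf\,dA$.
\end{proof}

\begin{proof}[Proof of Theorem~III]
For flat tori and horocycle flows $\mathbb K=0$. So $d\phi^t$ grows polynomially, and the
entropy vanishes.

Now let the flow be any one satisfying the assumptions. The linearized flow maps $I(v)$
increasingly onto $I(\phi^tv)$. Hence the bounded measurable function $r(v)=\min I(v)$
satisfies $\dot r+r^2+\mathbb K=0$ along orbits. Integration gives Hopf's identity
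\begin{equation}\label{hopf}
A\int_{SM}r^2\,d\mu+\int_Mf^2\,dA=-2\pi\chi .
\end{equation}
If $r=0$ almost everywhere, then $K-df(Jv)+f^2\equiv0$. So $f$ is constant and $K=-f^2$, and
we have one of the two model flows. By \eqref{hopf} this happens whenever $\chi\ge0$.

Let $\chi<0$. If $s=0$ almost everywhere, then Lemma~\ref{action} and the Cauchy--Schwarz
inequality give $\int_Mf^2\,dA\ge-2\pi\chi$. So again $r=0$ almost everywhere.

Suppose finally that $\mu(G)>0$. By Corollary~\ref{leaves}(a), and since $(g,f)$ is not
doubly critical, one of $c^\pm$ is less than $1$. Reversing the orientation of $M$ and the
sign of $f$ leaves the flow unchanged and interchanges $c^+$ and $c^-$. So we may assume
$c^-<1$. By Lemma~\ref{words} and the Fundamental Lemma~\ref{fund}, at least $2^n/(Cn)$
free homotopy classes contain a closed $f$-geodesic of length at most $Cn$. By
Lemma~\ref{entropy} the entropy is positive.
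\end{proof}

For Theorem~IV we use three known facts about magnetic flows on closed surfaces.
\begin{enumerate}
\item[(i)] Every energy $e>c$ carries a closed orbit, see \cite{Co,As}.
\item[(ii)] Almost every energy $e\in(0,c)$ carries a closed orbit of Morse index at most
one (V.~Assenza \cite{As}).
\item[(iii)] A uniquely ergodic magnetic flow with $c=1/2$ is a horocycle flow
(G.~P.~Paternain \cite{Pa}).
\end{enumerate}

\begin{proof}[Proof of Theorem~IV]
Since $\mu$ has full support, unique ergodicity implies minimality. So let the flow be
minimal. It has no closed orbits, and (i) gives $c\ge1/2$. By (ii) and a rescaling there
are constants $k_n\to1$ and closed $k_nf$-geodesics of index at most one. Their lengths are
bounded away from zero, because their curvatures are bounded. The lengths must then tend to
infinity, since otherwise a subsequence would converge to a closed $f$-geodesic.

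Two disjoint open arcs which both contain a pair of conjugate points would give index at
least two. So each of these curves has a half which is free of conjugate points. In the limit
we obtain a complete $f$-geodesic without conjugate points. Its orbit is dense, and having
conjugate points is an open condition. Hence the flow has no conjugate points.

By Theorem~II we have $c=1/2$, and the first statement follows from (iii). The second
follows from Theorem~III, since the flow has no closed orbits.
\end{proof}

\end{document}
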